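# Exotic great circle fibrations of spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth fibrations of the round sphere $S^{2n+1}$ by great circles whose base is not diffeomorphic to $\mathbb{CP}^n$. They exist for a set of $n$ of density one. This disproves Yang's conjecture and shows that not every great circle fibration can be deformed to a Hopf fibration. For every sufficiently large $n$, the space of smooth great circle fibrations does not deformation retract to the Hopf fibrations. We also construct exotic fibrations by great 3-spheres.

## 1. Introduction

A *great sphere fibration* is a smooth fibre bundle $S^M\to B$ whose fibres are great spheres. The base $B$ embeds in a Grassmannian and carries a tautological vector bundle $\tau$, whose sphere bundle is $S^M$. We give the space of fibrations the $C^\infty$ topology, and take circle fibres to be oriented. A deformation of fibrations is an isotopy of $B$ in the Grassmannian, so it preserves $(B,\tau)$ up to diffeomorphism. The same holds in families.

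The subject has been organised around three questions [H2, Question 1.1].

* **(a)** Is every great sphere fibration carried to a Hopf fibration by a diffeomorphism of the sphere?
* **(b)** Can every great sphere fibration be deformed to a Hopf fibration?
* **(c)** Does the space of great sphere fibrations deformation retract to the Hopf fibrations?

For circles, a positive answer to (a) is *Yang's conjecture*. Cahn, Gluck and Nuchi [CGN] call (c) "the best unsolved problem for great circle fibrations of spheres".

**Previous results.** Gluck and Warner [GW] answered all three questions positively for $S^3$. Harrison [H1] proved the analogous retraction for nondegenerate line fibrations of $\mathbb R^3$. Gluck, Warner and Yang [GWY] proved the topological version of (a) for 3-spheres in $S^7$ and 7-spheres in $S^{15}$.

For circles in higher dimensions, Sato published a proof of a PL version of (a), and Yang [Y] and McKay [M] published proofs of the smooth version. Flaws were later found in each; see the corrected version of [M]. What remains is McKay's theorem that (a) holds under a nondegeneracy hypothesis. No fibration violating that hypothesis was known. Cahn, Gluck and Nuchi [CGN] proved an infinitesimal version of (c), and Song [So] proved rigidity under a holomorphicity hypothesis.

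These questions were motivated by the Blaschke conjecture, a proof of which has been announced [O]. That statement concerns only the fibrations arising from Blaschke metrics.

**New results.** The answer to all three questions is no.

**Theorem A.**

1. *Let $p\ge5$ be prime. For every sufficiently large $n\equiv-p \pmod{p^2-1}$, there is a homotopy $2n$-sphere $\Sigma$ such that each $\mathbb{CP}^n\# i\Sigma$ is the base of a smooth great circle fibration of $S^{2n+1}$. For $0\le i\le (p-1)/2$ these bases are pairwise non-diffeomorphic.*
2. *The set of $n$ for which $S^{2n+1}$ has a smooth great circle fibration with base not diffeomorphic to $\mathbb{CP}^n$ has natural density one.*

For example, (a) and (b) fail for all large $n\equiv19\pmod{24}$. The number of components of the space of fibrations is unbounded as $n$ varies.

**Theorem B.** *For every sufficiently large $n$, some map from $S^k$, with $4\le k\le50$, to the space of great circle fibrations of $S^{2n+1}$ is not homotopic into the Hopf fibrations. Thus (c) fails for all large $n$.*

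**Theorem C.** *For every sufficiently large $n\equiv10\pmod{36}$, the sphere $S^{4n+3}$ has a smooth fibration by great 3-spheres that no diffeomorphism carries to a Hopf fibration.*

The examples are topologically equivalent to Hopf fibrations, so the topological version of (a) is not settled here. The proofs give no explicit lower bound for "sufficiently large".

**Method.** In a chart, a great circle fibration is a map $B$ such that $\cos t\cdot\mathrm{id}+\sin t\cdot B$ is a diffeomorphism for every $t$. Infinitesimally, $dB$ has no real eigenvalue. For $2\times2$ matrices this condition has two convex components, which drives the retraction in [H1].

We show that, after adding variables, such linear families can simulate any compact family of loops of diffeomorphisms (§2). This is a nonlinear form of the linearisation trick of Higman and of Atiyah and Bott [AB]. The number of added variables depends on the family. We therefore need one compact family that produces exotic spheres in arbitrarily high dimensions, and $v_2$-periodicity supplies it (§3). That step builds on the use of compositions in $PL_m/O_m$ by Burghelea and Lashof [BL] and by Crowley and Schick [CS].

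Exotic projective spaces themselves are not new. Hou, Kong and Xu [HKX] recently showed, using height-two homotopy theory, that $\mathbb{CP}^n$ has an exotic smooth structure for a set of $n$ of density one; see also [BB]. What is new here is their realisation by great circles.

**Conventions.** Let $\mathbb F$ be $\mathbb C$ or $\mathbb H$, and let $f=\dim_{\mathbb R}\mathbb F$. Let $\mathcal D_m$ be the group of diffeomorphisms of $\mathbb R^m$ supported in the open unit ball. For a closed oriented $D$-manifold $X$, let $q:X\to S^D$ have degree one. Brackets $[\,\cdot\,]$ denote the class in $\pi_*(G/O)$ of a homotopy sphere or of an element of a stable stem.

A homotopy equivalence $\theta:B\to X$ of closed manifolds has a normal invariant $\nu(\theta)\in[X,G/O]$. We use three standard properties [MM, W].

* **(N1)** It depends only on the homotopy class of $\theta$, is unchanged by precomposition with a diffeomorphism, and vanishes for diffeomorphisms.
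* **(N2)** The standard map $X\#\Sigma\to X$ has normal invariant $q^*[\Sigma]$.
* **(N3)** If $\theta$ is transverse to a submanifold $X_1$ and restricts to a homotopy equivalence $\theta_1:\theta^{-1}X_1\to X_1$, then $\nu(\theta)|_{X_1}=\nu(\theta_1)$.

## 2. Straightening

Let $U=\mathbb F^{a+1}$ and $W=\mathbb F^r$, as right vector spaces with their real inner products. Let $\rho:\mathbb{RP}(U)\to\mathbb{FP}^a$ be the projection from the real projective space of $U$.

Let $Z_0\to\mathbb{FP}^a$ be the vector bundle with fibre $Z_{0,\ell}=\mathrm{Hom}_{\mathbb F}(\ell,W)$. Taking graphs identifies its total space with $\mathbb{FP}^{a+r}\setminus\mathbb P(W)$. It has a metric for which evaluation $\mathrm{ev}_u:Z_{0,\ell}\to W$ is an isometry for every unit vector $u\in\ell$.

Let $\Lambda$ be a pointed finite complex. Call a pointed map
$$\gamma:\mathbb{FP}^a_+\wedge\Lambda\longrightarrow B\mathcal D_m$$
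*admissible* if $\gamma\circ(\rho_+\wedge1)$ is null-homotopic.

**Proposition 1.** *Let $\gamma$ be admissible. For every sufficiently large $r$ there is a splitting $Z_0=\mathbb R^m\oplus Y$ of real vector bundles with the following property.*

*Let $\kappa:Y\to\Lambda$ be any map equal to the base point outside a compact set. Let $Z\to Y$ be the $\mathbb R^m$-bundle classified by $y\mapsto\gamma(\ell\wedge\kappa(y))$ for $y\in Y_\ell$, so that $Z=Z_0$ outside a compact set. Form $B$ from $\mathbb{FP}^{a+r}$ by replacing $Z_0$ with $Z$.*

*Then $B$ is the base of a smooth fibration of $S(U\oplus W)$ by great $(f-1)$-spheres. The fibre over a point of $Z_\ell$ spans the graph of a real-linear map $\ell\to W$. Outside a compact subset of $Z$ the fibres are the Hopf fibres.*

*Likewise, a compactly supported map $\kappa:Y\times\mathbb R^k\to\Lambda$ gives a smooth family of fibrations over $S^k=\mathbb R^k\cup\{\infty\}$.*

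The lower bound on $r$ depends on $\gamma$ but not on $\kappa$. This will be essential.

*Proof.* We may take $\Lambda$ to be a compact manifold with boundary and $\kappa$ to be smooth. Represent $\gamma$ by a smooth $\mathbb R^m$-bundle $E\to\mathbb{FP}^a\times\Lambda$ with group $\mathcal D_m$, trivialised near $\mathbb{FP}^a\times\{*\}$. Thus $E$ is identified with the product bundle outside a compact set $\Gamma\subset E$.

By admissibility, the pullback of $E$ to $\mathbb{RP}(U)\times\Lambda$ has a compatible trivialisation. This is a smooth function $h(u,e)\in\mathbb R^m$, defined for $e\in E_{\ell,\lambda}$ and unit $u\in\ell$, such that:

* $h(-u,e)=h(u,e)$;
* each $h(u,\cdot):E_{\ell,\lambda}\to\mathbb R^m$ is a diffeomorphism;
* for $e\notin\Gamma$, $h(u,e)$ is the product coordinate of $e$.

Let $x(e)$ be the average of $h(u,e)$ over $u\in S(\ell)$.

*Step 1: make $h$ polynomial in $u$.* Put
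$$h_d(u,e)=C_d\int_{S(\ell)}\langle u,u'\rangle^{2d}\,h(u',e)\,du',$$
where $C_d$ gives the kernel total mass one. Writing $u'=ug$ with $g\in S(\mathbb F)$, this averages $h(ug,e)$ against $C_d(\mathrm{Re}\,g)^{2d}dg$, which concentrates at $g=\pm1$. Hence $h_d\to h$ in $C^1$, and $h_d=h$ off $\Gamma$. Fix $d$ so large that every $h_d(u,\cdot)$ is a diffeomorphism.

Let $\mathcal Q$ be the space of real quadratic forms on $U$, and put $P_j=\mathbb R^m\otimes\mathcal Q^{\otimes j}$. Let $N_u:P_j\to P_{j-1}$ evaluate the last factor at $u$. Define a smooth map $c:E\to P_d$, vanishing off $\Gamma$, by
$$c(e)=C_d\int_{S(\ell)}\big(h(u',e)-x(e)\big)\otimes\big(\langle\cdot,u'\rangle^2\big)^{\otimes d}\,du'.$$
Then
$$h_d(u,e)=x(e)+N_u^d\,c(e).\tag{1}$$

*Step 2: realise $N_u$ by maps linear in $u$.* Let $P=P_0\oplus\dots\oplus P_{d-1}$ be the orthogonal sum, and assume $r\ge(a+1)\dim P$. Embed $P\otimes_{\mathbb R}U$ isometrically in $W$ as an $\mathbb F$-subspace. Identify $w\in P$ with the $\mathbb F$-linear map $u\mapsto w\otimes u$. This makes $P$ a trivial subbundle of $Z_0$. Set
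$$Y=P_1\oplus\dots\oplus P_{d-1}\oplus P^\perp,$$
so that $Z_0=P_0\oplus Y=\mathbb R^m\oplus Y$.

For $\varphi\in\mathcal Q$, let $\hat\varphi$ be the symmetric operator with $\langle\hat\varphi u,u\rangle=\varphi(u)$. Define a linear map
$$T:Z_{0,\ell}\oplus P_d\to\mathrm{Hom}_{\mathbb R}(\ell,W)$$
to be zero on $P_0\oplus P^\perp$, and on $P_j=P_{j-1}\otimes\mathcal Q$, for $1\le j\le d$, by
$$T(w\otimes\varphi)(u)=w\otimes\hat\varphi u.$$
For unit $u\in\ell$ put $A_uz=\mathrm{ev}_u^{-1}\big((Tz)(u)\big)\in Z_{0,\ell}$.

Since $\hat\varphi u-\varphi(u)u$ is orthogonal to $u$, we have $A_uz\equiv N_uz \pmod{P^\perp}$ for $z\in P_j$ with $j\ge1$. Also $A_u$ kills $P_0\oplus P^\perp$. Therefore, for $c\in P_d$,
$$A_u^jc\equiv N_u^jc\pmod{P^\perp}\quad(1\le j\le d),\qquad A_u^{d+1}c=0.\tag{2}$$

*Step 3: a small perturbation of the identity.* Fix a smooth function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The Lipschitz constant of $z\mapsto\chi(|z|/L)A_uz$ is bounded independently of $u$ and of $L>0$. So we can fix $\varepsilon>0$ such that
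$$H_u(z)=z-\varepsilon\chi(|z|/L)A_uz$$
is a diffeomorphism of $Z_{0,\ell}$ for all $u$ and all $L$.

*Step 4: a nearly triangular diffeomorphism.* Replacing $\kappa(y)$ by $\kappa(\delta y)$ with $\delta>0$ is a compactly supported homotopy. We may therefore take
$$Z_\ell=\{(e,y):y\in Y_\ell,\ e\in E_{\ell,\kappa(\delta y)}\}.$$
Put $z(e,y)=x(e)+y\in Z_{0,\ell}$. Outside the compact set $\Gamma'=\{(e,y):e\in\Gamma\}$, this is the identification of $Z$ with $Z_0$. Define
$$\Psi_u(e,y)=z(e,y)+\sum_{j=1}^d\varepsilon^{j-d}A_u^j\,c(e).$$
By (1) and (2), the $P_0$-component of $\Psi_u$ is $\xi=h_d(u,e)$. In the global coordinates $(\xi,y)$ on $Z_\ell$,
$$\Psi_u(\xi,y)=\big(\xi,\ y+\eta(u,\xi,\kappa(\delta y))\big).$$
Here $\eta$ is smooth, compactly supported on $S(U)\times\mathbb R^m\times\Lambda$, and independent of $\delta$. Fix $\delta$ so small that the $y$-derivative of the last term has norm below $1/2$ everywhere. Then each $\Psi_u:Z_\ell\to Z_{0,\ell}$ is a diffeomorphism.

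*Step 5: the fibration.* Choose $L$ larger than $|z|$ and all $|\Psi_u|$ on $\Gamma'$. To $\zeta=(e,y)\in Z_\ell$, with $z=z(e,y)$, assign the real-linear map
$$\Phi(\zeta)=z-\varepsilon\chi(|z|/L)\,Tz+\varepsilon^{1-d}\,Tc(e)\ \in\ \mathrm{Hom}_{\mathbb R}(\ell,W).$$
We claim that, for every unit $u\in\ell$,
$$\Phi(\zeta)(u)=\mathrm{ev}_u\big(H_u(\Psi_u(\zeta))\big).\tag{3}$$
Off $\Gamma'$ this holds because $c=0$ and $\Psi_u=z$. On $\Gamma'$ both cutoffs equal one, and the sum telescopes by (2):
$$(1-\varepsilon A_u)\Psi_u(\zeta)=z-\varepsilon A_uz+\varepsilon^{1-d}A_uc(e).$$

By (3), the map $(u,\zeta)\mapsto(u,\Phi(\zeta)u)$ is a diffeomorphism from $\{(u,\zeta):\zeta\in Z_\ell,\ 0\ne u\in\ell\}$ onto $(U\setminus0)\times W$. So the graphs of the $\Phi(\zeta)$ smoothly fibre $S(U\oplus W)\setminus S(W)$ by great spheres.

Outside a compact subset of $Z$ we have $\Phi=z$. Hence the fibration is the Hopf fibration near $S(W)$, and it extends over $S(W)$ with base $B$.

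With parameters in $\mathbb R^k$, choose $\delta$ and $L$ uniformly. The resulting family is constant near infinity. ∎

## 3. One compact family, infinitely many exotic spheres

We use Morlet's equivalence $B\mathcal D_m\simeq\Omega_0^m(PL_m/O_m)$ for $m\geq5$ [BL, Theorem 4.4]. An element of $\pi_iB\mathcal D_m=\pi_{i-1}\mathcal D_m$ assembles to a diffeomorphism of $D^{i-1}\times D^m$. Regluing an $(i+m)$-disc by it gives its *Gromoll sphere*. Under Morlet's equivalence, this construction is the stabilisation map $\pi_{i+m}(PL_m/O_m)\to\pi_{i+m}(PL/O)$ [CS, §2].

For an odd prime $p$, let $V(1)$ be the cofibre of the Adams self-map of the mod $p$ Moore spectrum. It is finite and $KU$-acyclic, and its homology is a finite $p$-group. We consider families
$$b_t=j\circ v^t\circ\iota\in\pi^s_{D_t},\qquad D_t=D_0+t\omega.$$
Here $V$ is a shift of $V(1)$, and the stable maps are $\iota:S^{D_0}\to V$, $v:\Sigma^\omega V\to V$ and $j:V\to S^0$. There are two cases.

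**Complex case.** Take $\mathbb F=\mathbb C$, $p\ge5$ and $1\le a\le p-2$. Let $b_t=\beta_t$ be Smith's family, with $D_t=2(p^2-1)t-2p$. For $t\ge1$, $\beta_t$ has order $p$ and Adams–Novikov filtration exactly $2$ [Sm, R].

**Quaternionic case.** Take $\mathbb F=\mathbb H$, $p=3$ and $a=1$. The self-map $v=v_2^9$ of Behrens and Pemmaraju [BP] gives a family $\beta_{9t+1}$ of the above form. Multiply its map $j$ by $\beta_1^3$. Then $b_t=\beta_1^3\beta_{9t+1}$ and $D_t=144t+40$.

In both cases there is a stable map $\sigma:\mathbb{FP}^a\to S^f$, of degree prime to $p$ on $\mathbb{FP}^1$, such that
$$(\sigma\rho)\wedge j:\ \mathbb{RP}(U)_+\wedge V\to S^f\quad\text{is null.}\tag{4}$$

To see this, recall that the first positive stem with $p$-torsion is $2p-3$. Also $\mathbb{RP}(U)$ is stably $p$-locally the sphere of the same dimension. In the complex case, the obstructions to constructing $\sigma$, and the class $\sigma\rho$, lie in odd stems at most $2a-1\le2p-5$. They therefore vanish $p$-locally. In the quaternionic case take $\sigma=\mathrm{id}$. Then $\sigma\rho$ is 3-locally a multiple of $\alpha_1$, and (4) follows from Toda's relation $\alpha_1\beta_1^3=0$ [R].

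Write $\doteq$ for equality up to an integer factor prime to $p$.

**Proposition 2.** *In either case there are an integer $m$, a finite complex $\Lambda$ and an admissible map $\gamma:\mathbb{FP}^a_+\wedge\Lambda\to B\mathcal D_m$ with the following properties.*

1. *The restriction of $\gamma$ to $\mathbb{FP}^1_+\wedge\Lambda$ factors through a map $\gamma_1:S^f\wedge\Lambda\to B\mathcal D_m$.*
2. *For every large $t$ there is a map $\kappa_t:S^{D_t-m-f}\to\Lambda$ such that the Gromoll sphere $\Sigma_t$ of $\gamma_1\circ(1\wedge\kappa_t)$ satisfies $[\Sigma_t]\doteq[b_t]$.*

*Proof.* For $s$ large, $\Sigma^{s\omega-f}V$ is the suspension spectrum of a highly connected finite complex $\Lambda_0$. By Freudenthal's theorem we may assume that $\iota$, $v$ and
$$\sigma\wedge1:\mathbb{FP}^a\wedge\Lambda_0\to S^f\wedge\Lambda_0$$
are realised by maps of spaces. The stable map $jv^s$ gives a map $S^f\wedge\Lambda_0\to SG\to G/O$.

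The complexes $S^f\wedge\Lambda_0$ and $\mathbb{RP}(U)_+\wedge\Lambda_0$ are $KU$-acyclic, with finite $p$-primary reduced homology. By Sullivan's equivalence $G/PL[\frac12]\simeq BO[\frac12]$ [MM], their pointed mapping spaces into $G/PL$ are contractible. Hence, for these two complexes, homotopy classes of maps to $PL/O$ and to $G/O$ coincide.

We obtain a lift $\mu:S^f\wedge\Lambda_0\to PL/O$. By (4), its pullback to $\mathbb{RP}(U)_+\wedge\Lambda_0$ is null. By compactness, both $\mu$ and this null-homotopy lie in $PL_m/O_m$ for some $m\geq5$.

Now choose $l$ with $l\omega>m$, and set $\Lambda=\Sigma^{l\omega-m}\Lambda_0$. Let $\gamma$ correspond, by adjunction and Morlet's equivalence, to
$$\mathbb{FP}^a_+\wedge\Lambda\wedge S^m\xrightarrow{1\wedge v^l}\mathbb{FP}^a\wedge\Lambda_0\xrightarrow{\sigma\wedge1}S^f\wedge\Lambda_0\xrightarrow{\ \mu\ }PL_m/O_m.$$
It is admissible because $\rho$ and $v^l$ act on different factors. Property 1 holds by construction.

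For $t\ge s+l$, let $\kappa_t$ be the $(l\omega-m)$-fold suspension of $v^{t-s-l}\iota$. The image in $\pi_{D_t}(G/O)$ of the resulting element of $\pi_{D_t}(PL_m/O_m)$ is $\pm\deg(\sigma|_{\mathbb{FP}^1})\,[jv^t\iota]$. This proves property 2. ∎

## 4. The fibrations and their bases

Fix one of the cases of §3. Let $0\le k\le50$, and suppose that
$$f(r+1)+k=D_t,$$
with $3\mid r$ in the quaternionic case. Put $n=a+r$.

If $k=0$, let $X=\mathbb{FP}^n$ and $X_1=\mathbb P(\mathbb F^2\oplus W)=\mathbb{FP}^{r+1}$. If $k>0$, multiply both by $S^k$. Thus $\dim X_1=D_t$.

**Proposition 3.** *For all large $t$ there is a great sphere fibration of $S(\mathbb F^{n+1})$ with base $B$ (if $k=0$), or a family over $S^k$ whose bases form a bundle $B\to S^k$ (if $k>0$), with the following properties.*

1. *There is a homotopy equivalence $\theta:B\to X$, over $S^k$ when $k>0$, which pulls the Hopf tautological bundle back to $\tau$.*
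2. *$\nu(\theta)|_{X_1}\doteq q^*[b_t]$.*
3. *If $a=1$, then $B=X\#\Sigma$ with $[\Sigma]\doteq[b_t]$, and every multiple of $\Sigma$ also occurs.*

*Proof.* Take $\gamma$ from Proposition 2. Since $\gamma$ is independent of $t$, Proposition 1 applies once $t$ is large.

The bundle $Y\oplus\mathbb R^k$ has rank $N=D_t-m-f$. Its Thom space $\mathrm{Th}$ has cells in dimensions $N,N+f,\dots,N+fa$. There is a map $g:\mathrm{Th}\to S^N$ of degree prime to $p$ on each fibre. Indeed, we are in the stable range. In the complex case the obstructions lie in odd stems at most $2p-5$. In the quaternionic case $Y$ is stably a sum of $r$ copies of one bundle over $S^4$. The attaching map is then divisible by $3$ in $\pi_3^s=\mathbb Z/24$, so it is killed by $8$.

Make $g$ constant near the base point, and apply Proposition 1 with $\kappa=\kappa_t\circ g$.

Define $\theta(e,y)=x(e)+y$ on $Z$, and extend by the identity. The group of homeomorphisms of $D^m$ fixing the boundary is contractible, by the Alexander trick. Hence there is also a homeomorphism $\theta':Z\to Z_0$ over $Y$ (and over $S^k$) that is the identity outside a compact set. It is homotopic to $\theta$ by a straight-line homotopy in the fibres $\mathbb R^m$. The formula
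$$(u,\Phi(\zeta)u)\longmapsto(u,\theta'(\zeta)u),$$
extended by the identity on $W$, identifies the tautological bundles. This proves 1. It also shows that the fibrations are topologically equivalent to the Hopf fibration.

Suppose $a=1$. The classifying map of $Z$ factors as
$$\mathrm{Th}\longrightarrow S^f\wedge S^N\xrightarrow{\gamma_1(1\wedge\kappa_t)}B\mathcal D_m,$$
and the first map has degree $i_0$ prime to $p$. By Hopf's theorem, the first map is homotopic to one supported in a small ball $D^{N+f}$. So $B$ is obtained from $X$ by regluing the disc $D^{N+f}\times D^m$ by the Gromoll construction. Thus $B=X\#\Sigma$ with $\Sigma=\pm i_0\Sigma_t$, and $\theta$ is homotopic to the standard map. Composing $g$ with self-maps of $S^N$ gives all multiples of $\Sigma$. With (N2), this proves 2 and 3 when $a=1$.

For general $a$, the map $\theta$ commutes with the projections to $\mathbb{FP}^a$ and is the identity near $\mathbb P(W)$. It is therefore transverse to $X_1$. The preimage of $X_1$ is obtained by restricting $Z$ to $\mathbb{FP}^1$, so the preceding paragraph applies to it. Now use (N3). ∎

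## 5. Detection

**Lemma 4.** *Let $p\ge5$. Let $X=X'\cup e^D$ be a finite connected complex with only even-dimensional cells, where $D=|\beta_t|$, and let $q:X\to S^D$ collapse $X'$. Then $\beta_t\circ q$ is stably essential.*

*Proof.* Localise at $p$, and suppose $\beta_tq=0$. Then $\beta_t=g\circ\partial$, where $\partial:S^D\to\Sigma X'$ is the suspended attaching map and $g\in\tilde\pi^0(\Sigma X')$.

Each $\xi\in\widetilde{KU}{}^0(\Sigma^2X')$ gives a class $J\xi\in\tilde\pi^0(\Sigma X')$ by the complex $J$-homomorphism. We have $J\xi\circ\partial=J(\partial^*\xi)=0$, because $\widetilde{KU}{}^0(S^{D+1})=0$. So we may alter $g$ by such classes.

Since $\Sigma X'$ has no reduced rational cohomology in degrees $0$ and $-1$, the class $g$ is the Bockstein of a unique $\bar g\in\tilde\pi^{-1}(\Sigma X';\mathbb Z/p^\infty)$. Its $KU$-Hurewicz image is the $e$-invariant
$$e(g)\in\widetilde{KU}{}^0(\Sigma^2X')\otimes\mathbb Z/p^\infty.$$
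This is fixed by the Adams operation $\psi^l$, where $l$ is a primitive root modulo $p^2$. By Adams's computation [A], every $\psi^l$-fixed element of $\widetilde{KU}{}^0(S^{2i})\otimes\mathbb Z/p^\infty$ is the $e$-invariant of an element in the image of $J$. Both groups are cyclic, of order the $p$-part of $l^i-1$.

We arrange $e(g)=0$ by induction on the skeleta of $X'$. Suppose $e(g)$ vanishes on one skeleton. Since all cells are even, its restriction to the next skeleton comes from a unique, hence $\psi^l$-fixed, class on the quotient wedge of spheres. That class equals $e(J\xi)$ for some $\xi$ on the wedge. The pullback of $\xi$ extends over $\Sigma^2X'$, again because all cells are even. Subtract $J$ of this extension from $g$, and continue.

Now $\bar g$ has zero Hurewicz image in $KU$, hence in $KU\wedge MU$. The Hattori–Stong theorem [Hat] says that $MU_*\to KU_*MU$ is a split injection of abelian groups. The Spanier–Whitehead dual $S$ of $\Sigma X'$ has cells of one parity, so $MU\wedge S$ is a wedge of shifts of $MU$. It follows that $\bar g$ has zero $MU$-Hurewicz image. Thus $\bar g$ has Adams–Novikov filtration at least $1$.

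We obtain $\beta_t$ from $\bar g$ by applying two maps: the Bockstein $S/p^\infty\to\Sigma S$, and the dual of $\partial$. Both vanish on $MU_*$, the first because $MU_*S$ is torsion-free and the second by parity. Each therefore vanishes on the $E_2$-page and raises filtration. So $\beta_t$ has filtration at least $3$, a contradiction. ∎

**Lemma 5.** *For $n=36t+10$, the composite $\beta_1^3\beta_{9t+1}\circ q$ is stably essential on $\mathbb{HP}^n$.*

*Proof.* Localise at $3$. The Hurewicz map to $\pi_*\mathit{tmf}$ sends $\beta_1$ to $\beta$, and sends $\beta_{9t+1}$ to $\pm\Delta^{6t}\beta$ [BS, Theorem 6.5]. Also $\Delta^{6t}\beta^4\ne0$ [Ba]. It therefore suffices to show that $q^*:\pi_{4n}\mathit{tmf}\to\widetilde{\mathit{tmf}}{}^0(\mathbb{HP}^n)$ is injective. This holds if $\widetilde{\mathit{tmf}}{}^{-1}(\mathbb{HP}^{n-1})=0$.

Since $3\mid n-1$, the space $\mathbb{HP}^{n-1}$ is filtered with quotients $\mathbb{HP}^{3i}/\mathbb{HP}^{3i-3}$. For the generator $y\in H^4$ we have $\mathcal P^1y^j=\pm2j\,y^{j+1}$. So each quotient, and also its dual, is a shift of a complex $C=S^0\cup_{\alpha_1}e^4\cup_{\alpha_1}e^8$.

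Now $\mathit{tmf}\wedge C\simeq\mathit{tmf}_1(2)$, whose homotopy is concentrated in even degrees [Ma]. The choice of top attaching map does not matter, since $\pi_7\mathit{tmf}=0$. Hence $\widetilde{\mathit{tmf}}{}^*(\mathbb{HP}^{n-1})$ is concentrated in even degrees. ∎

In both lemmas, $q^*b_t$ is a nonzero element of odd order in $[X,SG]$. The kernel of $[X,SG]\to[X,G/O]$ is the image of $[X,SO]$. This is a finite 2-group, because $X$ has only even cells. Hence, in the setting of Proposition 3,
$$q^*[b_t]\ne0\ \text{ in }[X_1,G/O],\qquad\text{and so}\qquad\nu(\theta)\ne0.\tag{5}$$

## 6. Proofs of the theorems

### Proof of Theorem A

Every self-homotopy equivalence of $\mathbb{CP}^n$ is homotopic to the identity or to complex conjugation. Both are diffeomorphisms.

*Part 1.* Apply Proposition 3 with $a=1$, $k=0$ and $n=(p^2-1)t-p$. All the manifolds $\mathbb{CP}^n\# i\Sigma$ occur as bases. If $\mathbb{CP}^n\# i\Sigma$ and $\mathbb{CP}^n\# i'\Sigma$ are diffeomorphic, then $i\,q^*[\Sigma]=\pm i'q^*[\Sigma]$. By (5), $q^*[\Sigma]$ has order $p$, so $i\equiv\pm i'\pmod p$.

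*Part 2.* Let $a$ range over $1,\dots,p-2$, with $k=0$. By (5) and (N1), the base is not diffeomorphic to $\mathbb{CP}^n$, where $n=(p^2-1)t-(p+1-a)$. So exotic bases exist for all but finitely many elements of
$$\mathcal A_p=\{n:\ n+c\equiv0\ (\mathrm{mod}\ p^2-1)\text{ for some }3\le c\le p\}.$$
It remains to show that finite unions of these periodic sets have density tending to one.

The set $\mathcal A_p$ has density $\delta_p=(p-2)/(p^2-1)$, and $\sum\delta_p=\infty$. For primes $p<p'$, put $g=\gcd(p^2-1,p'^2-1)$. Counting pairs $c\equiv c'\pmod g$ shows that $\mathcal A_p\cap\mathcal A_{p'}$ has density at most
$$\delta_p\delta_{p'}+\delta_p\,g/(p'^2-1).$$
By Chebyshev's inequality, it suffices to prove that $\sum_{p<p'}g/(p\,p'^2)$ converges.

Consider the terms with $Q\le p'<2Q$. Write $p^2-1=gA$ and $p'^2-1=gA'$.

*Terms with $A'\ge Q^{1/10}$.* For each $p$ there are $O(Q^\epsilon)$ divisors $g$ of $p^2-1$. For each $g$ there are $O(Q^\epsilon(Q/g+1))$ solutions of $p'^2\equiv1\pmod g$ in the range. Since $g\le4Q^{19/10}$, these terms total $O(Q^{3\epsilon-1/10})$.

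*Terms with $A'<Q^{1/10}$.* Here $p^2\gg Q^{19/10}$, so
$$\left|\frac{p'^2}{p^2}-\frac{A'}A\right|=\frac{A'-A}{Ap^2}=O(Q^{-9/5}).$$
Distinct fractions $p'/p$ differ by at least $1/(4Q^2)$. So each of the at most $Q^{1/5}$ pairs $(A,A')$ arises $O(Q^{1/5})$ times. Each term is at most $1/p$, so these terms total $O(Q^{2/5-19/20})$.

Summing over powers of two $Q$ gives convergence. ∎

### Proof of Theorem C

Apply the quaternionic case of Proposition 3 with $k=0$ and $n=36t+10$. Then $r=36t+9$ is divisible by $3$, as required.

Suppose a diffeomorphism carries the Hopf fibration to the resulting fibration. It induces a diffeomorphism $\phi:\mathbb{HP}^n\to B$. Since $\mathrm{Diff}(S^3)\simeq O(4)$ [Ha], the bundle $\phi^*\tau$ is isomorphic to the Hopf tautological bundle $\tau_0$. Thus $g=\theta\phi$ satisfies $g^*\tau_0\cong\tau_0$ as real vector bundles.

Oriented 4-plane bundles on $\mathbb{HP}^n$ are classified by maps to $B\mathrm{Spin}(4)=\mathbb{HP}^\infty\times\mathbb{HP}^\infty$, and reversing orientation swaps the factors. The bundles $\tau_0$ and $g^*\tau_0$ correspond to $(\mathrm{inc},*)$ and $(\mathrm{inc}\circ g,*)$. Since $\mathrm{inc}$ is essential, $\mathrm{inc}\circ g\simeq\mathrm{inc}$. Cellular approximation gives $g\simeq\mathrm{id}$. Then $\nu(\theta)=0$, contradicting (5). ∎

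### Proof of Theorem B

Take $p=5$ and $a=1$. Given a large $n$, choose $t$ such that $k=48t-10-2n$ lies in $\{4,6,\dots,50\}$. Proposition 3 gives a family over $S^k$ and a map $\theta:B\to X^{(n)}=S^k\times\mathbb{CP}^n$. Its normal invariant factors through the top cell, so by (5),
$$\nu(\theta)\ne0,\qquad\nu(\theta)|_{X^{(n-1)}}=0.\tag{6}$$
Suppose the family is homotopic to a family of Hopf fibrations. We show that this can happen for only finitely many $n$.

A family of Hopf fibrations is a family of complex structures on $\mathbb R^{2n+2}$. It defines a complex vector bundle $\xi$ over $S^k$, and $B\cong\mathbb P(\xi)$ as smooth bundles. The generator of $H^2(B)$ has vanishing $(n+1)$st power, because this holds in $X^{(n)}$. The projective bundle formula then gives $c_{k/2}(\xi)=0$. Since $k\le2n$, the bundle $\xi$ is trivial.

Hence there is a diffeomorphism $\phi:X^{(n)}\to B$ over $S^k$. After composing with conjugation if necessary, $g=\theta\phi$ fixes the generator of $H^2$. So $g$ is induced by a map $S^k\to\mathcal F_n$, where $\mathcal F_n$ is the space of $S^1$-equivariant self-maps of $S^{2n+1}$.

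We need two facts about these spaces (compare [BeS]).

*Joining with the identity gives a $(2n-1)$-connected map $\mathcal F_{n-1}\to\mathcal F_n$.* Restriction to the last circle is a fibration $\mathcal F_n\to S^{2n+1}$. Its fibre is the space of sections of a bundle over $\mathbb{CP}^{n-1}$ with fibre $\Omega^2S^{2n+1}$. The map from $\mathcal F_{n-1}$ to this space of sections is induced fibrewise by the double suspension $S^{2n-1}\to\Omega^2S^{2n+1}$. The double suspension is $(4n-3)$-connected and the base has dimension $2n-2$, which gives the claim.

*The space $\mathcal F_{26}$ is connected, and $\pi_k\mathcal F_{26}$ is finite for even $k$.* It is the space of sections of an $S^{53}$-bundle over $\mathbb{CP}^{26}$, and the even-degree homotopy groups of $S^{53}$ are finite.

So $g$ is homotopic to the map $g_n$ obtained by repeated joins from one of finitely many maps $S^k\to\mathcal F_{26}$, with $k\le50$ even. Each of these maps determines a sequence of self-equivalences $g_i$ of $X^{(i)}$, for $i\ge26$.

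The preimage of $X^{(i-1)}$ under $g_i$ is $X^{(i-1)}$, and near it $g_i$ is a map of normal bundles covering $g_{i-1}$. By (N3), $\nu(g_i)$ restricts to $\nu(g_{i-1})$. Each sequence therefore has at most one index $i$ with $\nu(g_{i-1})=0$ and $\nu(g_i)\ne0$. By (6), $n$ is such an index. This leaves only finitely many possible $n$. ∎
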